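\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm-int}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\MA}{\operatorname{MA}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\h}{\textup{h}}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}

\title{Heights of Drinfeld modular varieties for singular metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the height of the moduli space of Drinfeld modules, in every rank and over every global function field, with respect to the Hodge bundle and Taguchi's singular metric. Divided by the degree, it is minus a sum of logarithmic derivatives of the zeta function, plus an explicit local term. That term is the normalized local height of a singular toric metric. This establishes, in all dimensions, the function field counterpart of the formula predicted for the height of the moduli space of abelian varieties.
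\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The degree of a modular variety is typically a product of special values of zeta functions. Its height, the arithmetic counterpart of the degree, is expected to involve the derivatives of the same functions. A basic obstacle to proving this is that the natural metrics become singular at the boundary, so that even defining the height requires a limit process.

The guiding example is the moduli stack $\mathcal{A}_g$ of principally polarized abelian varieties with its Hodge bundle $\overline{\omega}$. Its height was defined by Burgos, Kramer and K\"uhn~\cite{BKK}. Burgos and Kramer~\cite{BK} record the conjectural formula
\begin{equation}\label{Ag}
\h(\mathcal{A}_g;\overline{\omega})=-\deg(\omega)\Big(\sum_{i=1}^{g}\frac{\zeta'(1-2i)}{\zeta(1-2i)}+a\log 2+b\Big),\qquad a,b\in\mathbb{Q}.
\end{equation}
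The case $g=1$ is due to Bost and K\"uhn~\cite{K}, and the case $g=2$ to Jung and von Pippich~\cite{JvP}. With such metrics in view, Peralta~\cite{P1,P2} extended the toric height formula of Burgos, Philippon and Sombra~\cite{BPS} to singular metrics, over archimedean and non-archimedean fields.

In this article we prove the analog of \eqref{Ag} over global function fields, in all dimensions and with all constants determined. A singular toric metric occurs in the answer: its local height is the term that takes the place of $a\log 2+b$. We make no claim about \eqref{Ag} itself.

\subsection{Drinfeld modular varieties}
Let $F$ be a global function field, $\infty$ a place whose residue field has $Q$ elements, and $A$ the ring of functions regular away from $\infty$. Put $\zeta_A(s)=\sum_{\mathfrak{c}}N\mathfrak{c}^{-s}$, where $\mathfrak{c}$ runs over the non-zero ideals of $A$. Let $X_r/F$ be the Satake compactification of the coarse moduli space of Drinfeld $A$-modules of rank $r$. It has dimension $r-1$ and carries an ample Hodge bundle $\omega$.

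Taguchi~\cite{Tag} introduced the counterpart $\overline{\omega}$ of the Faltings metric. At the finite places it is given by stable reduction. At $\infty$, the invariant differential of the module with period lattice $\Lambda$ has norm $D(\Lambda)^{1/r}$, where $D$ is the normalized covolume. For $r\geq 2$ this metric is singular along the boundary.

Wei~\cite{Wei} proved a Kronecker limit formula in arbitrary rank and used it to compute the heights of CM \emph{points} of $X_r$. In a different direction, Feng, Yun and Zhang~\cite{FYZ} express arithmetic volumes of moduli stacks of shtukas through derivatives of $L$-functions. Their volumes are regularized by a cohomological trace and involve no metric at $\infty$. We are not aware of an earlier computation of $\h(X_r;\overline{\omega})$ for any $r\geq 2$.

\subsection{Main results}
We define the height for a singular metric as in~\cite{P1}, by taking an infimum over continuous semipositive metrics (Definition~\ref{def-height}). Put
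\begin{displaymath}
\kappa_r(Q)\coloneqq\frac12\sum_{m=1}^{r-1}\binom{r}{m}\frac{m^m(r-m)^{r-m}}{r^r}\cdot\frac{Q^m+1}{Q^m-1}.
\end{displaymath}

\begin{thm-int}\label{main}
For every $F$, every place $\infty$ and every $r\geq 1$, the height of $X_r$ is finite and
\begin{displaymath}
\h(X_r;\overline{\omega})=-\deg_\omega(X_r)\Big(\sum_{i=0}^{r-1}\frac{\zeta_A'(-i)}{\zeta_A(-i)}+\kappa_r(Q)\log Q\Big).
\end{displaymath}
\end{thm-int}

Height and degree scale in the same way under finite covers, so the formula holds with any level structure. Up to an elementary factor, the degree is $\zeta_A(0)\zeta_A(-1)\cdots\zeta_A(1-r)$ (Proposition~\ref{degree}). We also obtain the heights of the special subvarieties attached to maximal orders, in every dimension (Corollary~\ref{special}). In dimension zero this recovers Wei's formula for maximal orders.

The next theorem explains the local term. Recall that the roof function of a toric metric is the Legendre--Fenchel transform of its tropicalization.

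\begin{thm-int}\label{toric}
Let $A=\FF_q[t]$ and $r\geq 2$. Use the coefficients of $\varphi_t(Z)=tZ+\sum_{i=1}^r G_i\,(tZ)^{q^i}$ to identify $X_r$ with the weighted projective space $\mathbb{P}(q-1,\ldots,q^r-1)$. Then Taguchi's metric at $\infty$ is a singular semipositive toric metric. Its roof function $\vartheta$ is integrable on the simplex $\Pi$ of $\omega$, and its local toric height is
\begin{displaymath}
r!\int_\Pi\vartheta=-\deg_\omega(X_r)\,\kappa_r(q)\log q.
\end{displaymath}
\end{thm-int}

The proof of Theorem~\ref{main} is an induction on $r$ through the divisor of the discriminant. Burgos and Kramer~\cite{BK} suggest an induction of this kind for $\mathcal{A}_g$, modelled on Siegel's volume computation. Both terms of the induction formula are infinite, so we truncate the metric. The truncation creates Monge--Amp\`ere mass whose contribution does not vanish in the limit. We show that this contribution is an average, over the ideals of $A$, of translates of one function that depends only on $r$ and $Q$. The averaging produces $\zeta_A'/\zeta_A$, and the toric case determines the asymptotics of that function.

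In the toric case, we show that certain mixed heights satisfy the relations of the $q$-Klyachko algebra of Nadeau and Tewari~\cite{NT}. We evaluate them with a cyclic version of the random walk used in that paper.

\subsection{Notation and conventions}
The constant field of $F$ is $\FF_q$. All absolute values of $F$ are normalized, and $|\cdot|$ is the one at $\infty$, so that $|a|=\#(A/aA)$. We write $\mathcal{O}_\infty\subset F_\infty\subset\mathbb{C}_\infty$ for the valuation ring, the completion and its completed algebraic closure. We normalize $\vol(\mathcal{O}_\infty)=1$ and put $\rho\coloneqq\vol(F_\infty/A)=q^{\textup{genus}(F)-1}$. Analytic spaces are Berkovich spaces, norms are ultrametric, and $x^+=\max(x,0)$. The letter $C$ denotes positive constants that may change from line to line.

\section{Review of heights, lattices and Drinfeld modules}
This section collects the known results that we use.

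\subsection{Heights and measures}\label{heights}
Let $X/F$ be a variety of dimension $d$ with a finite morphism to a weighted projective space, and let $\omega$ be the pullback of the $\mathbb{Q}$-line bundle $\mathcal{O}(1)$. At every finite place we use the metric of the standard model. We describe a metric at $\infty$ by its \emph{weight}. This is a function $\psi$ on the analytified punctured cone with $\psi(c\cdot y)=\psi(y)+\log|c|$, and a section $s$ of $\omega^k$ has $-\log\|s\|=k\psi-\log|s|$.

A \emph{Fubini--Study weight} is a finite maximum of functions $k_i^{-1}\log|s_i|+c_i$, where the sections $s_i$ of $\omega^{k_i}$ have no common zero and $c_i\in\mathbb{R}$. Such weights are continuous and semipositive.

For continuous semipositive weights, let $\langle\psi_0,\ldots,\psi_d\rangle_X$ be the mixed global height divided by $\deg_\omega(X)$. We write $\langle\psi\rangle_X$ when all entries equal $\psi$, and use the same notation for effective cycles. Let $\mu(\psi_1,\ldots,\psi_d)$ be the Chambert-Loir measure at $\infty$, normalized to have mass $1$, and let $\mu_{\mathfrak{p}}$ be its analog at a finite place $\mathfrak{p}$.

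We use the following facts from \cite[\S\S1.4--1.5]{BPS} and \cite{CLT}. The measures do not charge proper subvarieties. The bracket is symmetric, affine in each entry, and invariant under finite surjective pullback. Moreover,
\begin{equation}\label{variation}
\langle\psi_0,\psi_1,\ldots,\psi_d\rangle_X-\langle\psi_0',\psi_1,\ldots,\psi_d\rangle_X=\int(\psi_0-\psi_0')\dd\mu(\psi_1,\ldots,\psi_d),
\end{equation}
and every non-zero section $s$ of $\omega^k$ gives
\begin{equation}\label{induction0}
\langle\psi_0,\ldots,\psi_d\rangle_X=\langle\psi_1,\ldots,\psi_d\rangle_{\operatorname{div}(s)}+\int\Big(\psi_0-\frac{\log|s|}{k}\Big)\dd\mu(\psi_1,\ldots,\psi_d)-\sum_{\mathfrak{p}}\int\frac{\log\|s\|_{\mathfrak{p}}}{k}\dd\mu_{\mathfrak{p}}.
\end{equation}
For $d=0$ the first term on the right is $0$.

\begin{dfn}\label{def-height}
Let $\tau$ be a decreasing limit of continuous semipositive weights. We define $\langle\tau\rangle_X$ as the infimum of $\langle\psi\rangle_X$ over all continuous semipositive $\psi\geq\tau$. The \emph{height} of $X$ for $\tau$ is $\deg_\omega(X)\langle\tau\rangle_X$.
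\end{dfn}

By \eqref{variation} and Dini's theorem, $\langle\tau\rangle_X$ is the limit of $\langle\psi\rangle_X$ along any family of continuous semipositive weights decreasing to $\tau$.

We also need the local theory of Chambert-Loir and Ducros~\cite{CLD}; see also \cite[\S8]{BE}. On a smooth analytic space of dimension $d$, consider functions that are locally finite maxima of functions $c+k^{-1}\log|f|$ with $f$ invertible. Any $d$ of them have a positive mixed Monge--Amp\`ere measure. This measure is local and multiadditive, and it agrees with the unnormalized Chambert-Loir measure for Fubini--Study weights. Under a finite \'etale map, the measure of the pulled back functions pushes forward to the degree times the original measure. Finally, the measure vanishes on an open set in each of the following cases:
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} One of the functions is of the form $c+k^{-1}\log|f|$ with $f$ invertible.
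\item\label{V2} All the functions are pulled back along a morphism to a space of dimension less than $d$.
\end{enumerate}

\subsection{Lattices}
A \emph{lattice} of rank $j$ is a projective $A$-module $\Lambda$ of rank $j$ with a norm on $\Lambda_\infty=\Lambda\otimes F_\infty$. The norm admits an orthogonal basis $(e_i)$. It determines a Haar measure by $\vol(\bigoplus\mathcal{O}_\infty e_i)=\prod\|e_i\|$, independently of the basis. Put
\begin{displaymath}
D(\Lambda)\coloneqq\rho^{-j}\vol(\Lambda_\infty/\Lambda).
\end{displaymath}
Then $D$ is multiplicative in exact sequences, for the induced and quotient norms. Linearly independent vectors $\lambda_1,\ldots,\lambda_j\in\Lambda$ satisfy Hadamard's inequality
\begin{equation}\label{hadamard}
\textstyle D(\Lambda)\,[\Lambda:\sum A\lambda_i]\leq\prod\|\lambda_i\|,
\end{equation}
with equality if they are orthogonal.

If $A=\FF_q[t]$, every lattice has an orthogonal $A$-basis~\cite{Mah}. Restriction of scalars gives \emph{Minkowski's theorem} for any $A$: there are independent $\lambda_i\in\Lambda$ with $\prod\|\lambda_i\|\leq C\,D(\Lambda)$, where $C$ depends only on $A$ and $j$.

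Let $V=F_\infty^r$ with $r\geq 2$, let $L\subset V$ be a discrete cocompact $A$-submodule, and put $G=\operatorname{SL}(V)$ and $\Gamma=\operatorname{SL}(L)$. We give $\Gamma\backslash G$ its invariant probability measure. For $1\leq k<r$ and measurable $f\geq0$ on $V^k$, \emph{Siegel's mean value formula} states that
\begin{equation}\label{siegel}
\int_{\Gamma\backslash G}\ \sum_{\substack{\lambda_1,\ldots,\lambda_k\in L\\ \textup{independent}}}f(\gamma^{-1}\lambda_1,\ldots,\gamma^{-1}\lambda_k)\dd\gamma=\vol(V/L)^{-k}\int_{V^k}f.
\end{equation}
For a fixed Haar measure on $G$, the covolume of $\Gamma$ is $\rho^{r^2-1}\zeta_A(2)\cdots\zeta_A(r)$ times a constant independent of $A$ and $L$. By strong approximation, both statements follow from the fact that special linear groups have Tamagawa number one~\cite[Chapter~III]{Weil}.

\subsection{Drinfeld modules}\label{drinfeld}
Our references are \cite{Dr,DH,Hub,Pink}. A Drinfeld module $\varphi$ of rank at most $r$ is given by polynomials
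\begin{displaymath}
\textstyle\varphi_a(Z)=aZ+\sum_{i=1}^{r\deg a}g_i(a)Z^{q^i},\qquad a\in A,\quad\deg a=\log_q|a|.
\end{displaymath}
Let $a$ run over a finite set of non-constant generators of $A$, and give $g_i(a)$ the degree $q^i-1$. These coefficients define a closed subscheme of a weighted projective space over $A$. In every fibre, the modules of rank $j$ form a locus of pure dimension $j-1$, and over $F$ this locus is irreducible.

The variety $X_r$ is the normalization of the closure of the rank $r$ locus over $F$, and $\omega$ is its Hodge bundle. The model metrics at the finite places are those given by stable reduction. The rank $r$ locus is the non-vanishing locus of the \emph{discriminant} $\Delta_a=g_{r\deg a}(a)$, for any non-constant $a$. Put
\begin{displaymath}
\delta\coloneqq(|a|^r-1)^{-1}\log|\Delta_a|.
\end{displaymath}

Over a complete algebraically closed field $K\supset F_\infty$, Drinfeld modules correspond to lattices $\Lambda\subset K$. The exponential $e(w)=w\prod_{\lambda\neq0}(1-w/\lambda)$ satisfies $e(aw)=\varphi_a(e(w))$. The action of $c\in K^\times$ on the cone sends $\Lambda$ to $c^{-1}\Lambda$.

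Let $\Omega\subset\mathbb{P}^{r-1,\textup{an}}_{\mathbb{C}_\infty}$ be Drinfeld's period domain. It parametrizes $F_\infty$-linear embeddings $z\colon V\to K$ up to scalars, and $G$ acts by $\gamma z=z\circ\gamma^{-1}$. Each $z$ gives a norm on $V$ up to scaling. We always use the \emph{normalized} norm, whose Haar measure is the standard one. The map from $\Omega$ to the space of normalized norms is proper, and $G$ acts properly and cocompactly~\cite{Ber}.

The components $X_L$ of $(X_r)_{\mathbb{C}_\infty}$ are indexed by the $\#\operatorname{Pic}(A)$ isomorphism classes of modules $L$ as above. The map $z\mapsto z(L)$ identifies $\operatorname{GL}(L)\backslash\Omega$ with the rank $r$ part of $X_L^{\textup{an}}$.

\section{The Taguchi metric}
We show that Definition~\ref{def-height} applies to Taguchi's metric, and we transfer the relevant integrals to $\Omega$.

\subsection{Approximation by continuous metrics}
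For a point with lattice $\Lambda$, put
\begin{displaymath}
\sigma\coloneqq\max_{\lambda\in\Lambda\setminus0}(-\log|\lambda|),\qquad\tau_j\coloneqq\max_{\Lambda'\subset\Lambda,\ \operatorname{rk}\Lambda'=j}\Big(-\frac1j\log D(\Lambda')\Big),
\end{displaymath}
with $\tau_j=-\infty$ if $\operatorname{rk}\Lambda<j$. Taguchi's metric on $X_r$ has weight $\tau_r$. Minkowski's theorem gives $\tau_j\leq\sigma+C$.

\begin{prop}\label{FS}
For $1\leq j\leq r$ and $S\in\mathbb{R}$, the weights $\sigma$ and $\max(\tau_j,\sigma-S)$ on $X_r$ are Fubini--Study.
\end{prop}
\begin{proof}
The product defining $e$ shows that $|e(w)|\geq|w|$ if $w$ is a shortest element of $w+\Lambda$, with equality if $|w|<e^{-\sigma}$. Hence, for non-constant $b\in A$, the weight $\sigma$ is the maximum of $-\log|bx|$ over the non-zero $x\in\varphi[b]$.

Let $b=b_0b_1$ with $b_1$ non-constant. For $x\in\varphi[b]^j$, let $K_x$ be the kernel of the induced map $(A/b)^j\to\varphi[b]$. Call $x$ \emph{admissible} if $K_x\subset b_1(A/b)^j$, and put
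\begin{displaymath}
\tau_{j,b}\coloneqq\max_{x\textup{ admissible}}\frac1j\log\frac{\#K_x}{|b|^j\,|x_1\cdots x_j|}.
\end{displaymath}
For admissible $x$, write $x_i=e(\lambda_i/b)$ with $\lambda_i$ shortest in its class modulo $b\Lambda$. The relations among the $\lambda_i$ form a direct summand of $A^j$ that vanishes modulo $b_1$, so the $\lambda_i$ are independent. With $\Lambda_0=\sum A\lambda_i$ we have $K_x\cong(\Lambda\cap b^{-1}\Lambda_0)/\Lambda_0$. Thus \eqref{hadamard} gives $\tau_{j,b}\leq\tau_j$.

We now choose $b$ so that equality holds wherever $\tau_j\geq\sigma-S$. Let $\Lambda'$ compute $\tau_j$; it is saturated. Take Minkowski vectors $\mu_1,\ldots,\mu_j\in\Lambda'$, ordered by length, and let $d_i$ be the distance from $\mu_i$ to the $F_\infty$-span of the preceding ones. Since $\prod d_i=D(\sum A\mu_i)$, the index of $\sum A\mu_i$ is at most $C$ and $d_i\geq|\mu_i|/C$.

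Fix $a\in A$ such that every element of $F_\infty$ is within $1/C$ of $a^{-1}A$. Then we can find $\lambda_i\in a\mu_i+\sum_{k<i}A\mu_k$ with $|\lambda_i|=|a|d_i$. These vectors are orthogonal and span a sublattice $\Lambda_0\subset\Lambda'$ of index at most $C'=|a|^jC$. If $\tau_j\geq\sigma-S$, equality in \eqref{hadamard} gives $|\lambda_i|\leq C'e^{jS}e^{-\sigma}$. Choose $b_0$ killing every $A$-module of order at most $C'$, and $b_1$ such that $|b|>C'e^{jS}$. Then $x_i=e(\lambda_i/b)$ is an admissible tuple with $K_x\cong\Lambda'/\Lambda_0$ and $|x_i|=|\lambda_i/b|$. Therefore
\begin{displaymath}
\max(\tau_j,\sigma-S)=\max(\tau_{j,b},\sigma-S).
\end{displaymath}

It remains to express the right-hand side through sections. Let $Y$ be the normalization of the cone in the splitting field of $\varphi_b$. The reciprocals of the non-zero roots $x$ of $\varphi_b$ are regular on $Y$. At a point of $Y$, the roots lying in the local ring form an $A$-module, which specializes isomorphically to the $b$-torsion at that point. The reciprocals of the other roots vanish there. So at every point, $\tau_{j,b}$ is computed by the generically admissible tuples.

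Fix the value of $\#K_x$, and form the monic polynomial $Z^n+\sum s_iZ^{n-i}$ whose roots are the corresponding functions $(x_1\cdots x_j)^{-1}$. Its coefficients are homogeneous, Galois invariant and regular on $Y$, so suitable powers of them are sections on $X_r$. The largest absolute value of a root is $\max|s_i|^{1/i}$. The same argument applies to $\sigma$. Since $\sigma$ is finite everywhere, the sections obtained have no common zero.
\end{proof}

We may therefore put
\begin{displaymath}
\eta_r(A)\coloneqq\langle\tau_r\rangle_{X_r}=\h(X_r;\overline{\omega})/\deg_\omega(X_r)\in\mathbb{R}\cup\{-\infty\}.
\end{displaymath}

\subsection{The discriminant}
The weights we use are functions of the lattice, so they make sense on $X_r$ and on $X_{r-1}$.

\begin{lem}\label{induction}
Let $\psi_0,\ldots,\psi_{r-1}$ be such weights, continuous and semipositive on both varieties. Then
\begin{displaymath}
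\langle\psi_0,\ldots,\psi_{r-1}\rangle_{X_r}=\langle\psi_1,\ldots,\psi_{r-1}\rangle_{X_{r-1}}+\int(\psi_0-\delta)\dd\mu(\psi_1,\ldots,\psi_{r-1}),
\end{displaymath}
where the first term on the right is $0$ if $r=1$.
\end{lem}
\begin{proof}
Apply \eqref{induction0} to a power of $\Delta_a$. For dimension reasons, each component of its divisor maps finitely onto the closure of the rank $r-1$ locus. The measure $\mu_{\mathfrak{p}}$ is supported at points that reduce to generic points of $(r-1)$-dimensional subvarieties of the fibre at $\mathfrak{p}$. In that fibre, the zero locus of $\Delta_a$ has dimension at most $r-2$. Hence the finite places contribute nothing.
\end{proof}

The next lemma is a form of the Kronecker limit formula of~\cite{Wei}. We include the short proof.

\begin{lem}\label{kronecker}
Let $\Lambda\subset K$ be a lattice of rank $r$, and let $B_x\subset\Lambda_\infty$ be the closed ball of radius $e^x$. Put $n(x)=\#(\Lambda\cap B_x)$ and $v(x)=\vol(B_x)/\vol(\Lambda_\infty/\Lambda)$. Then $n(x)=v(x)$ for large $x$, and
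\begin{displaymath}
-\delta=\int_{-\infty}^0(n-1-v)\dd x+\int_0^\infty(n-v)\dd x.
\end{displaymath}
\end{lem}
\begin{proof}
The first claim holds as soon as $\Lambda+B_x=\Lambda_\infty$. The logarithm of the Gauss norm of $e$ at radius $e^x$ is
\begin{equation}\label{N}
N(x)=x+\sum_{\lambda\neq0}(x-\log|\lambda|)^+=x+\int_{-\infty}^x(n-1).
\end{equation}
Put $W(x)=\int_{-\infty}^xv$, and let $c$ be the right-hand side of the claimed formula. For large $x$ we have $N(x)=W(x)+c$, and the functional equation of $e$ gives $N(x+\log|a|)=\log|\Delta_a|+|a|^rN(x)$. Since $W(x+\log|a|)=|a|^rW(x)$, we get $c=-\delta$.
\end{proof}

\begin{cor}[Wei]\label{rank1}
We have $\eta_1(A)=-\zeta_A'(0)/\zeta_A(0)$.
\end{cor}
\begin{proof}
Let $Z_\Lambda(s)=\sum_{\lambda\neq0}|\lambda|^{-s}=s\int_{\mathbb{R}}(n-1)e^{-sx}\dd x$. Since $v(x)e^{-x}$ is periodic, the meromorphic continuations of the integrals of $ve^{-sx}$ over the two half-lines add up to zero. The lemma then gives $Z_\Lambda(0)=-1$ and $Z_\Lambda'(0)=-\delta$. So $D(\Lambda)^sZ_\Lambda(s)$ has value $-1$ and derivative $\tau_1-\delta$ at $s=0$. By Lemma~\ref{induction}, $\eta_1(A)$ is the average of $\tau_1-\delta$ over the ideal classes. The sum of $D(\Lambda)^sZ_\Lambda(s)$ over these classes is $(q-1)\zeta_A(s)$.
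\end{proof}

\subsection{Measures on the period domain}
Let $r\geq2$, fix $L$, and put $c_L=\vol(V/L)$. We view weights as functions on $\Omega$ by evaluating them at normalized norms. In particular, $\tau_r=\log\rho-\frac1r\log c_L$ is constant.

\begin{dfn}
A weight on $\Omega$ is \emph{elementary} if, over every bounded set of normalized norms, it is a finite maximum of functions
\begin{equation}\label{elementary}
\textstyle c-\sum_kt_k\log\|\lambda_k\|,\qquad c\in\mathbb{R},\quad\lambda_k\in V\setminus0,\quad t_k\in\mathbb{Q}_{\geq0},\quad\sum_kt_k=1.
\end{equation}
For elementary weights, $\MA(\psi_1,\ldots,\psi_{r-1})$ is the mixed measure of the functions $\psi_i+\log\|\lambda_0\|$, for any $\lambda_0\neq0$. We write $\MA(\psi)$ when all entries equal $\psi$.
\end{dfn}

Let $B$ be a bounded set of normalized norms. By compactness of $\mathbb{P}(V)$ and the ultrametric inequality, there is a finite set $\Sigma\subset V\setminus0$ such that each function $\|\lambda\|$ is, on $B$, a constant multiple of some $\|\lambda'\|$ with $\lambda'\in\Sigma$. Hence a finite-valued supremum of functions \eqref{elementary} is elementary, provided that the $t_k$ have bounded denominators. This applies to $\sigma$ and to all $\tau_j$.

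\begin{lem}\label{mass}
Let $\mathcal{K}\subset\Omega$ be compact. There is a constant $C$ such that $\MA(\psi_1,\ldots,\psi_{r-1})(\gamma\mathcal{K})\leq C$ for all $\gamma\in G$ and all elementary weights $\psi_i$.
\end{lem}
\begin{proof}
The class of elementary weights is stable under $G$, so we may take $\gamma=1$. Choose $\Sigma$ as above for a neighbourhood of the image of $\mathcal{K}$. Let $Z$ be the closure of the graph of the rational map $(1/\lambda)_{\lambda\in\Sigma}$ on $\mathbb{P}^{r-1}$. Then $\Omega$ is open in $Z^{\textup{an}}$, and the $1/\lambda$ generate a line bundle on $Z$.

Near $\mathcal{K}$, each $\psi_i$ is a maximum of functions \eqref{elementary} with $\lambda_k\in\Sigma$. We may add to this maximum the functions $-\log\|\lambda\|-c$ for $\lambda\in\Sigma$, with $c$ large. The result is a Fubini--Study weight on $Z$. So the mass is at most the degree of the line bundle.
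\end{proof}

Choose a non-zero, compactly supported continuous function $\beta\geq0$ of the normalized norm, such that $\int_G\beta(\gamma^{-1}z)\dd\gamma$ does not depend on $z$. Let $\mathcal{K}\subset\Omega$ be its support. For a $\Gamma$-invariant measure $\nu$ on $\Omega$, put
\begin{displaymath}
\M(\nu)\coloneqq\int_{\Gamma\backslash G}\int_\Omega\beta(\gamma^{-1}z)\dd\nu(z)\dd\gamma.
\end{displaymath}
By unfolding, this is a fixed multiple of the mass of $\nu$ on $\Gamma\backslash\Omega$. Finally, put
\begin{displaymath}
u\coloneqq\sum_{\lambda\in L\setminus0}(-\log\|\lambda\|)^+=\int_{-\infty}^0(n-1)\dd x,
\end{displaymath}
and note that $\sigma\leq u$.

\begin{prop}\label{integration}
The following statements hold:
\begin{enumerate}
\item The numbers $\M((1+u)\MA(\psi_1,\ldots,\psi_{r-1}))$ are bounded uniformly over all elementary weights.
\item Let $f_n$ be $\Gamma$-invariant Borel functions of the norm with $|f_n|\leq C(1+u)$, tending to $0$ uniformly on compact sets. Then $\M(|f_n|\MA(\psi_1,\ldots,\psi_{r-1}))\to0$, uniformly over all elementary weights.
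\item We can scale $\beta$ so that $\int\beta\MA(\tau_r)=1$. Then, for Fubini--Study weights on $X_L$ that are elementary on $\Omega$, and for integrable $f$,
\begin{displaymath}
\int_{X_L^{\textup{an}}}f\dd\mu(\psi_1,\ldots,\psi_{r-1})=\M(f\MA(\psi_1,\ldots,\psi_{r-1})).
\end{displaymath}
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{mass}, we have $\M(|f|\MA(\psi_1,\ldots,\psi_{r-1}))\leq C\int_{\Gamma\backslash G}\sup_{\gamma\mathcal{K}}|f|\dd\gamma$. For a fixed norm $\|\cdot\|_0$,
\begin{displaymath}
\sup_{\gamma\mathcal{K}}u\leq\sum_{\lambda\in L\setminus0}(C-\log\|\gamma^{-1}\lambda\|_0)^+,
\end{displaymath}
and the right-hand side is integrable by \eqref{siegel}. This gives (i), and dominated convergence gives (ii).

Let $\Gamma'\subset\Gamma$ be a principal congruence subgroup of non-trivial level. Then $\Gamma'\backslash\Omega$ is a smooth Zariski open part of a finite cover of $X_L$, and $\Omega\to\Gamma'\backslash\Omega$ is locally a finite \'etale quotient. By Subsection~\ref{heights}, the formula in (iii) holds up to a positive factor independent of $f$ and the $\psi_i$.

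To find this factor, take $f=1$ and all weights equal to $\max(\tau_r,\sigma-S)$. This weight equals $\tau_r$ on open sets that exhaust $\Omega$ as $S\to\infty$. Applying (ii) to the indicator functions of their complements, we see that the factor is $\M(\MA(\tau_r))$. This equals $\int\beta\MA(\tau_r)$, because $\MA(\tau_r)$ is $G$-invariant.
\end{proof}

From now on $\beta$ is scaled in this way. Neither $\beta$ nor $\MA(\tau_r)$ depends on $A$ or $L$.

\section{The toric case}
In this section $A=\FF_q[t]$, and \emph{all logarithms, including those in weights and heights, are taken to base $q$}. Since $\zeta_A(s)=(1-q^{1-s})^{-1}$, Theorem~\ref{main} for this ring is the identity
\begin{equation}\label{goal}
\eta_r(A)=-\sum_{j=1}^r\frac{q^j}{q^j-1}-\kappa_r(q).
\end{equation}

\subsection{A family of mixed heights}
Let $\Lambda$ be a lattice of any rank, with orthogonal basis $(\lambda_j)$, and put $x_j=\log|\lambda_j|$, ordered increasingly. Let $\nu_1\leq\nu_2\leq\cdots$ list the numbers $x_j+m$ for $m\in\mathbb{Z}_{\geq0}$, with multiplicities. Put $\Phi_0=0$ and
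\begin{displaymath}
\Phi_k\coloneqq-\sum_{j=1}^k(q^j-q^{j-1})\nu_j,\qquad\sigma_k\coloneqq\frac{\Phi_k}{q^k-1}\qquad(k\geq1).
\end{displaymath}
Thus $\sigma_k$ is the largest average of $-\log|\lambda|$ over $q^k-1$ distinct non-zero lattice vectors, so it is elementary. It is also the largest average of $-\log|t^kx|$ over $q^k-1$ distinct non-zero points $x\in\varphi[t^k]$. By the last part of the proof of Proposition~\ref{FS}, it is Fubini--Study.

The loci $\nu_k=\nu_{k+1}$ in the next lemma were studied by Gekeler~\cite{Gek}.

\begin{lem}\label{klyachko}
Let $r\geq2$, and let $*$ stand for any $r-2$ of the weights $\sigma_l$. The measure $\mu(\sigma_k,*)$ on $X_r$ is carried by the set where $\nu_k=\nu_{k+1}$. For $k\geq2$,
\begin{displaymath}
\langle\sigma_k,\sigma_k,*\rangle=p_k\langle\sigma_{k+1},\sigma_k,*\rangle+(1-p_k)\langle\sigma_{k-1},\sigma_k,*\rangle,\qquad p_k=\frac{q^{k+1}-1}{(q+1)(q^k-1)}.
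\end{displaymath}
\end{lem}
\begin{proof}
Where $\nu_k<\nu_{k+1}$, the set of the $q^k-1$ shortest non-zero vectors is locally constant on $\Omega$, and \ref{V1} applies. The relation follows from \eqref{variation} and the identity
\begin{displaymath}
\Phi_{k+1}+q\Phi_{k-1}-(q+1)\Phi_k=(q^{k+1}-q^k)(\nu_k-\nu_{k+1}).\qedhere
\end{displaymath}
\end{proof}

\begin{prop}\label{consecutive}
Put $a_{r,i}=\langle\sigma_{i+1},\ldots,\sigma_{i+r}\rangle_{X_r}$ for $i\geq0$. Then
\begin{displaymath}
\lim_{i\to\infty}(a_{r,i}+i)=-r-\sum_{j=1}^{r-1}\frac1{q^j-1}.
\end{displaymath}
\end{prop}
\begin{proof}
The measure $\mu(\sigma_{i+1},\ldots,\sigma_{i+r-1})$ is carried by lattices of rank $r$ with $\nu_{i+1}=\cdots=\nu_{i+r}$. Scale such a lattice so that this common value is $0$. Each of the $r$ progressions $x_j+\mathbb{Z}_{\geq0}$ then contains $0$, so the $x_j$ are non-positive integers with sum $-i$. Hence $v(x)=q^{i+r+r\lfloor x\rfloor}$, we have $n(x)=v(x)$ for $x\geq0$, and $\Phi_{i+r}=\Phi_i=\int_{-\infty}^0(n-1)$. Lemma~\ref{kronecker} gives $-\delta=\Phi_i-q^{i+r}/(q^r-1)$. Therefore
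\begin{displaymath}
\frac{\Phi_{i+r}-q^r\Phi_i}{q^r-1}-\delta=-\frac{q^{i+r}}{q^r-1}
\end{displaymath}
almost everywhere. The first term is an affine combination of $\sigma_{i+r}$ and $\sigma_i$. By Lemma~\ref{induction},
\begin{displaymath}
\frac{(q^{i+r}-1)\,a_{r,i}-q^r(q^i-1)\,a_{r,i-1}}{q^r-1}=a_{r-1,i}-\frac{q^{i+r}}{q^r-1},\qquad a_{0,i}=0,
\end{displaymath}
where the term with $a_{r,i-1}$ is absent for $i=0$.

Put $P_{r,i}=\prod_{j=1}^r(q^{i+j}-1)/(q^j-1)$ and $B_r(z)=\sum_iP_{r,i}\,a_{r,i}\,z^i$. The $q$-binomial theorem gives $\sum_iP_{r,i}z^i=\prod_{j=0}^r(1-q^jz)^{-1}$. Multiplying the recursion by $P_{r-1,i}z^i$ and summing, we get
\begin{displaymath}
(1-q^rz)B_r(z)=B_{r-1}(z)-\frac1{1-q^{-r}}\prod_{j=1}^r\frac1{1-q^jz}.
\end{displaymath}
By induction on $r$,
\begin{displaymath}
B_r(z)=-\Big(\prod_{j=1}^r\frac1{1-q^jz}\Big)\sum_{j=1}^r\frac1{(1-q^{-j})(1-q^jz)}.
\end{displaymath}
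The pole of both series closest to $0$ is $z=q^{-r}$. Expanding there gives
\begin{displaymath}
a_{r,i}=-(i+1)+\sum_{j=1}^{r-1}\frac1{q^j-1}-\sum_{j=1}^{r-1}\frac{1-q^{-r}}{(1-q^{-j})(1-q^{j-r})}+o(1).
\end{displaymath}
The $j$-th term of the last sum equals $1+(q^j-1)^{-1}+(q^{r-j}-1)^{-1}$, which yields the claim.
\end{proof}

\subsection{Passing to the singular metric}

\begin{thm}\label{polynomial}
The identity \eqref{goal} holds for every $r\geq1$.
\end{thm}
\begin{proof}
By Corollary~\ref{rank1}, we may assume $r\geq2$. On $\Omega$ we have $\tau_r=-\frac1r\sum x_j$ and
\begin{displaymath}
|\nu_k-k/r+\tau_r|\leq1+x_r-x_1\leq1+r(\sigma-\tau_r).
\end{displaymath}
The weight $-\sigma_k$ is the average of $\nu_{k-m}$ over $0\leq m<k$, with coefficients proportional to $q^{-m}$. Hence
\begin{equation}\label{domination}
|\sigma_k+k/r-\tau_r|\leq C(1+u)\qquad\textup{for all }k.
\end{equation}
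If $k$ is large in terms of $x_r-x_1$, then $\nu_{k+1},\ldots,\nu_{k+r}$ are the first unused terms of the $r$ progressions, so their sum is $k-r\tau_r$. As $\sum_{m\geq0}m(1-q^{-1})q^{-m}=1/(q-1)$, it follows that
\begin{equation}\label{limit}
\psi^{(i)}\coloneqq\frac1r\Big(\sum_{j=1}^r\sigma_{i+j}+i-\frac1{q-1}\Big)\longrightarrow\tau_r,\qquad\sigma_{i+r}-\sigma_i\longrightarrow-1,
\end{equation}
uniformly on compact sets. The second limit is obtained from the first by taking differences.

Compare $\psi^{(i)}$ with $\max(\tau_r,\sigma-i)$, changing one entry of the bracket at a time by \eqref{variation}. Proposition~\ref{integration}, together with \eqref{domination} and \eqref{limit}, shows that $\langle\psi^{(i)}\rangle\to\eta_r(A)$.

For $\mathbf{k}\in\mathbb{Z}^r$ and large $i$, put $H_i(\mathbf{k})=\langle\sigma_{i+k_1},\ldots,\sigma_{i+k_r}\rangle+i$. For fixed $\mathbf{k}$, this is bounded in $i$ by Proposition~\ref{consecutive}, Proposition~\ref{integration} and \eqref{domination}. Let $H$ be a pointwise limit along a subsequence. It is symmetric. By \eqref{limit} and Proposition~\ref{integration}, it decreases by $1$ when $r$ is added to an entry. By Lemma~\ref{klyachko},
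\begin{displaymath}
(q+1)H(k,k,*)=qH(k+1,k,*)+H(k-1,k,*).
\end{displaymath}
Expanding $\langle\psi^{(i)}\rangle$ and applying Proposition~\ref{parking}, we obtain
\begin{displaymath}
\eta_r(A)=\frac1{r^r}\sum_{\mathbf{k}\in\{1,\ldots,r\}^r}H(\mathbf{k})-\frac1{q-1}=H(1,\ldots,r)-\kappa_r(q)-\frac1{q^r-1}.
\end{displaymath}
Proposition~\ref{consecutive} gives the value of $H(1,\ldots,r)$, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{toric}]
Let $w=\sum_{k\leq j}c_k\lambda_k/t$ with $c_k\in\FF_q$ and $c_j\neq0$. By orthogonality, $|w-\lambda|=\max(|w|,|\lambda|)$ for all $\lambda\in\Lambda$. Hence $\log|e(w)|=N(x_j-1)$, with $N$ as in \eqref{N}. The function $N$ is strictly increasing, and its restriction to $(-\infty,x_j]$ is determined by $x_1,\ldots,x_{j-1}$. So the Newton polygon of $\varphi_t$ determines the $x_j$, as observed in~\cite{Gek}. Therefore $\tau_r$ depends only on the $|G_i|$, that is, it is toric.

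The first paragraph of the proof of Proposition~\ref{FS} gives $\sigma=\max_i(q^i-1)^{-1}\log|G_i|$, which is the canonical toric weight. Its measure sits at the Gauss point, where $\sigma-\delta=-q^r/(q^r-1)$. By Lemma~\ref{induction}, $\langle\sigma\rangle_{X_r}=-\sum_{j=1}^rq^j/(q^j-1)$.

Let $\vartheta_S$ be the roof function of $\max(\tau_r,\sigma-S)$. By \cite[Theorem~5.1.6]{BPS},
\begin{displaymath}
r!\int_\Pi\vartheta_S=\deg_\omega(X_r)\big(\langle\max(\tau_r,\sigma-S)\rangle-\langle\sigma\rangle\big).
\end{displaymath}
The functions $\vartheta_S$ decrease to $\vartheta$. Monotone convergence and \eqref{goal} give the stated integral. By \cite[Theorems~1 and~2]{P1}, it is the local toric height.
\end{proof}

\begin{ex}
For $r=2$ the constant can be checked directly. If $(x_1,x_2)=(0,m)$ with $m\in\mathbb{Z}_{\geq1}$, then $\tau_2=-m/2$, $\log|G_1|=0$ and $\log|G_2|=-q(q^m-1)$. Parametrizing $\Pi$ by $y\in[0,1]$, we find
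\begin{displaymath}
\vartheta(y)=-\sum_{m\geq0}\Big(\frac12-\frac{q^{m+1}}{q+1}\,y\Big)^+,\qquad2\int_0^1\vartheta\dd y=-\frac{q+1}{4(q-1)}=-\kappa_2(q).
\end{displaymath}
The roof function is unbounded, so this metric lies outside the continuous theory.
\end{ex}

\section{Arbitrary global function fields}
We return to a general ring $A$ and to natural logarithms.

\subsection{The truncated integral}
Let $r\geq2$. Fix a character of $F_\infty$ that is trivial on the maximal ideal but not on $\mathcal{O}_\infty$. It identifies $V^*$ with the Pontryagin dual of $V$, and we give $V^*$ the dual Haar measure. For $\xi\in V^*\setminus0$, we use the dual of the normalized norm to define functions on $\Omega$:
\begin{displaymath}
x_\xi\coloneqq-\log\|\xi\|,\qquad w_\xi\coloneqq\int_0^{x_\xi^+}\vol(B_x)\dd x,\qquad\chi_{\xi,T}\coloneqq\tau_r+\frac{(x_\xi-T)^+}{r-1}.
\end{displaymath}
Note that $w_\xi\leq e^{rx_\xi}$. Up to an additive constant, $x_\xi$ is the maximum of $-\sum\log\|\lambda_i\|$ over the bases of $\ker\xi$ with a given determinant. Hence $\chi_{\xi,T}$ is elementary, and by \ref{V2} its measure vanishes where $x_\xi>T$. Put
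\begin{displaymath}
J(T)\coloneqq\int_{V^*}\Big(\int_\Omega\beta\,w_\xi\MA(\chi_{\xi,T})\Big)\dd\xi,\qquad J_A(T)\coloneqq\frac1{\zeta_A(r)}\sum_{\mathfrak{c}}N\mathfrak{c}^{-r}J(T-\log N\mathfrak{c}).
\end{displaymath}
The function $J$ depends only on $r$ and the local field $F_\infty$. The inner integral is locally constant in $\xi\neq0$. It vanishes unless $C^{-1}e^{-T}\leq\|\xi\|_0\leq C$, and it is at most $C\|\xi\|_0^{-r}$ by Lemma~\ref{mass}. Thus
\begin{equation}\label{Jbound}
0\leq J(T)\leq C(1+T^+).
\end{equation}

For $T,S\geq0$, consider the Fubini--Study weight
\begin{displaymath}
\psi_{T,S}\coloneqq\max\Big(\tau_r,\ \tau_{r-1}-\frac{T}{r-1},\ \sigma-S\Big),
\end{displaymath}
and let $\mu_{T,S}$ be its normalized Chambert-Loir measure on $X_L$.

\begin{prop}\label{key}
Put $s_L=\log(Q\rho)+\frac1r\log c_L$. For each large $T$ there is a number $S(T)$ such that
\begin{displaymath}
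\int_{X_L^{\textup{an}}}(\psi_{T,S}-\delta)\dd\mu_{T,S}=\log(Q\rho^2)-s_L+J_A(T+s_L)+o(1)
\end{displaymath}
as $T\to\infty$, uniformly in $S>S(T)$.
\end{prop}
\begin{proof}
Write $\psi=\psi_{T,S}$ and $T'=T/(r-1)$. Let $L^*\subset V^*$ be the annihilator of $L$; it has covolume $c_L^{-1}$. A vector $\xi$ annihilates $B_x$ if and only if $x<x_\xi$. Poisson summation gives $n(x)=v(x)\,(1+\#\{\xi\in L^*\setminus0\mid x<x_\xi\})$. By Lemma~\ref{kronecker},
\begin{equation}\label{split}
\psi-\delta=(\psi+u_0)+c_L^{-1}\sum_{\xi\in L^*\setminus0}w_\xi,\qquad u_0\coloneqq u-\int_{-\infty}^0v\dd x.
\end{equation}
We integrate the two terms using Proposition~\ref{integration}.

\emph{Step 1: the first term.} Suppose that $\tau_{r-1}\leq\tau_r+T'$ at a point. Let $m_1\leq\cdots\leq m_r$ be the successive minima of $L$ there. Their product lies between two positive constants, and \eqref{hadamard} gives $m_1\cdots m_{r-1}\geq C^{-1}e^{-T}$. So $m_r\leq Ce^T$, and $m_1$ is bounded below in terms of $T$. We may therefore choose $S(T)\geq0$ such that
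\begin{equation}\label{ST}
\tau_{r-1}\leq\tau_r+T'\quad\Longrightarrow\quad\sigma\leq\tau_r+S(T).
\end{equation}
For $S>S(T)$ we have $\psi=\tau_r$ on the open set $\{\tau_{r-1}<\tau_r+T'\}$, and these sets exhaust $\Omega$. Moreover $|\psi+u_0|\leq C(1+u)$. By Proposition~\ref{integration}(ii),
\begin{displaymath}
\M((\psi+u_0)\MA(\psi))=\M((\tau_r+u_0)\MA(\tau_r))+o(1).
\end{displaymath}
By \eqref{siegel}, the average of $u_0(\gamma z)$ over $\Gamma\backslash G$ is $0$ for every $z$. Since $\MA(\tau_r)$ is $G$-invariant, the main term is the constant $\tau_r=\log(Q\rho^2)-s_L$.

\emph{Step 2: hyperplane sublattices.} For $\xi\in L^*\setminus0$, define the ideal $\mathfrak{c}=\mathfrak{c}(\xi)$ by $L^*\cap F\xi=\mathfrak{c}^{-1}\xi$. Put $L_\xi=L\cap\ker\xi$ and $\tau_\xi=-\frac1{r-1}\log D(L_\xi)$, so that $\tau_{r-1}=\max_\xi\tau_\xi$.

The lattices $\xi(L)$ and $\mathfrak{c}^{-1}$ in $F_\infty$ are annihilators of each other, so their covolumes have product $Q^{-1}$. The quotient norm on $V/\ker\xi\cong F_\infty$ is $|\cdot|/\|\xi\|$. Hence $L/L_\xi$ has covolume $N\mathfrak{c}/(Q\rho\|\xi\|)$, and multiplicativity gives
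\begin{equation}\label{hyperplane}
(r-1)(\tau_\xi-\tau_r)=x_\xi+\log N\mathfrak{c}(\xi)-s_L.
\end{equation}
Thus $\psi_\xi\coloneqq\max(\tau_r,\tau_\xi-T')$ equals $\chi_{\xi,\,T+s_L-\log N\mathfrak{c}(\xi)}$.

Apply \eqref{siegel} to the lattices $\mathfrak{b}L^*$ and use M\"obius inversion over the ideals $\mathfrak{b}$. This shows that the average of $\sum_{\mathfrak{c}(\xi)=\mathfrak{c}}f(\gamma^{-1}\xi)$ is $c_LN\mathfrak{c}^{-r}\zeta_A(r)^{-1}\int f$, for every integrable $f$. The measures $w_\xi\MA(\chi_{\xi,T})$ are $G$-equivariant in $\xi$. Therefore
\begin{equation}\label{unfold}
\M\Big(c_L^{-1}\sum_{\xi\in L^*\setminus0}w_\xi\MA(\psi_\xi)\Big)=J_A(T+s_L).
\end{equation}
It remains to show that replacing each $\MA(\psi_\xi)$ by $\MA(\psi)$ changes this by $o(1)$.

\emph{Step 3: comparison of the measures.} Let $E_\xi\subset\Omega$ be the set where $\tau_{\xi'}-T'\geq\psi_\xi$ for some $\xi'\in L^*\setminus F\xi$. We claim that $\MA(\psi)=\MA(\psi_\xi)$ near every $z\notin E_\xi$, provided that $T$ is large and $S>S(T)$.

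On a compact set, only finitely many of the functions $\tau_{\xi'}$ exceed a given bound. So $\psi=\max(\psi_\xi,\sigma-S)$ near $z$. If $\tau_\xi(z)\leq\tau_r+T'$, then $\tau_{r-1}(z)\leq\tau_r+T'$, and \eqref{ST} gives $\psi=\psi_\xi$ near $z$.

Otherwise $\psi_\xi=\tau_\xi-T'$ near $z$, and $D(L/L_\xi)\geq C^{-1}e^T$ there. Every vector of $L\setminus L_\xi$ then has norm at least $C^{-1}e^T$, while $m_1\leq C$. So for large $T$, the weight $\sigma$ is computed by vectors of $L_\xi$. Near $z$, both $\psi$ and $\psi_\xi$ are then pulled back along the map $\Omega\to\mathbb{P}^{r-2,\textup{an}}$ given by restriction to $\ker\xi$. Both measures vanish by \ref{V2}, which proves the claim.

\emph{Step 4: the error term.} Since $\operatorname{Pic}(A)$ is finite, the vector $\xi'$ in the definition of $E_\xi$ can be chosen with $N\mathfrak{c}(\xi')\leq C$. By \eqref{hyperplane}, it then satisfies $x_{\xi'}\geq\max(x_\xi,T)-C$. By Lemma~\ref{mass} and Step 3, the error is at most
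\begin{displaymath}
C\int_{\Gamma\backslash G}\ \sum_{\substack{\xi,\xi'\in L^*\\ \textup{independent}}}f(\gamma^{-1}\xi,\gamma^{-1}\xi')\dd\gamma.
\end{displaymath}
Here $f(\xi,\xi')=\|\xi\|_0^{-r}$ if $\|\xi\|_0\leq C$ and $\|\xi'\|_0\leq C\min(\|\xi\|_0,e^{-T})$, and $f=0$ otherwise.

For $r=2$, the sum vanishes for large $T$ by \eqref{hadamard}. For $r\geq3$, formula \eqref{siegel} with $k=2$ bounds the error by
\begin{displaymath}
C\int_{\|\xi\|_0\leq C}\|\xi\|_0^{-r}\min(\|\xi\|_0,e^{-T})^r\dd\xi\leq C(1+T)e^{-rT}.
\end{displaymath}
Together with \eqref{split}, Step 1 and \eqref{unfold}, this proves the proposition.
\end{proof}

\subsection{The height formula}

\begin{proof}[Proof of Theorem~\ref{main}]
We argue by induction on $r$, starting from Corollary~\ref{rank1}. Let $r\geq2$, and put $R_A(T)=J_A(T)-T$.

Apply Lemma~\ref{induction} with all weights equal to $\psi_{T,S}$. On $X_{r-1}$, these weights decrease to $\tau_{r-1}-T/(r-1)$ as $S\to\infty$, so the boundary term tends to $\eta_{r-1}(A)-T$. The integral is an average of the integrals over the $X_L$, with coefficients $m_L$ that do not depend on the weight. Proposition~\ref{key} gives
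\begin{equation}\label{step}
\lim_{S\to\infty}\langle\psi_{T,S}\rangle_{X_r}=\eta_{r-1}(A)+\log(Q\rho^2)+\sum_Lm_LR_A(T+s_L)+o(1).
\end{equation}
As $T\to\infty$, the left-hand side tends to $\eta_r(A)$.

First apply \eqref{step} to $A_0=\FF_Q[t]$. This ring has the same local field as $A$, and hence the same function $J$. There is only one $L$, and the heights are finite by Theorem~\ref{polynomial}. So $R_{A_0}(T)$ has a finite limit. The ring $A_0$ has $Q^k$ ideals of norm $Q^k$, whence
\begin{displaymath}
J(T)=\frac{J_{A_0}(T)-Q^{1-r}J_{A_0}(T-\log Q)}{1-Q^{1-r}}.
\end{displaymath}
Thus $J(T)-T$ tends to a finite limit $j_r(Q)$.

Now return to $A$. By \eqref{Jbound} and the existence of this limit, $|J(T-\ell)-T|\leq C+\ell$ for all $T,\ell\geq0$. Dominated convergence gives
\begin{displaymath}
\lim_{T\to\infty}R_A(T)=j_r(Q)-\frac1{\zeta_A(r)}\sum_{\mathfrak{c}}\frac{\log N\mathfrak{c}}{N\mathfrak{c}^r}=j_r(Q)+\frac{\zeta_A'(r)}{\zeta_A(r)}.
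\end{displaymath}
In particular, $\eta_r(A)$ is finite. The function $\zeta_F(s)=\zeta_A(s)/(1-Q^{-s})$ satisfies $\zeta_F(1-s)=\rho^{2s-1}\zeta_F(s)$. Taking logarithmic derivatives at $s=r$, we can rewrite the limit of \eqref{step} as
\begin{displaymath}
\eta_r(A)-\eta_{r-1}(A)=-\frac{\zeta_A'(1-r)}{\zeta_A(1-r)}+c_r(Q),
\end{displaymath}
where $c_r(Q)$ is the same for $A$ and $A_0$. By Theorem~\ref{polynomial} for $A_0$, it equals $(\kappa_{r-1}(Q)-\kappa_r(Q))\log Q$. This completes the induction.
\end{proof}

For completeness we record the degree. The formula is closely related to Gekeler's mass formula~\cite{Gek92}, and we do not claim it as new.

\begin{prop}\label{degree}
We have $\deg_\omega(X_r)=(-1)^r(q-1)\prod_{i=0}^{r-1}\zeta_A(-i)$.
\end{prop}
\begin{proof}
For $r=1$ this is the identity $\#\operatorname{Pic}(A)=-(q-1)\zeta_A(0)$. Let $r\geq2$. By the proof of Proposition~\ref{integration}, $\deg_\omega(X_L)$ is the mass of $\MA(\tau_r)$ on the quotient of $\Omega$ by $\operatorname{GL}(L)/\FF_q^\times$. Since $[\operatorname{GL}(L):\Gamma]=\#\FF_q^\times$, this is the covolume of $\Gamma$ times a constant depending only on $r$ and $Q$.

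Sum over $L$ and apply the functional equation. We find that $\deg_\omega(X_r)$ is $(q-1)\prod_{i=0}^{r-1}\zeta_A(-i)$ times such a constant. For $\FF_Q[t]$ the degree is $(Q-1)/\prod_{i=1}^r(Q^i-1)$, so the constant is $(-1)^r$.
\end{proof}

Finally, let $F'/F$ be an extension of degree $n$ with a single place above $\infty$, whose residue field has $Q'$ elements. Let $A'$ be the integral closure of $A$ in $F'$. We view it as an $A$-lattice, normed by the extension of $|\cdot|$. Let $X'$ be the compactified moduli space of Drinfeld $A'$-modules of rank $r'$, regarded as a variety over $F$. Restriction to $A$ maps it finitely onto a special subvariety of the compactified moduli space in rank $nr'$.

\begin{cor}\label{special}
For the pullback of $\overline{\omega}$ to $X'$, we have
\begin{displaymath}
\frac{\h(X';\overline{\omega})}{\deg_\omega(X')}=-\frac1n\Big(\sum_{i=0}^{r'-1}\frac{\zeta_{A'}'(-i)}{\zeta_{A'}(-i)}+\kappa_{r'}(Q')\log Q'+r'\log D(A')\Big).
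\end{displaymath}
\end{cor}
\begin{proof}
Restriction to $A$ preserves the Hodge bundle, the stable models and the period lattice. The normalized absolute value of $F'$ is $|\cdot|^n$. Computing with an orthogonal basis over the completion of $F'$ gives $D(\Lambda)=D'(\Lambda)D(A')^{r'}$, where $D'$ is the covolume relative to $A'$. Hence $\tau_{nr'}=\frac1n(\tau'_{r'}-\log D(A'))$, where $\tau'_{r'}$ is Taguchi's weight for $A'$. Ratios of height to degree over $F$ are $1/n$ times those over $F'$, and adding a constant $c$ to the weight adds $r'c$ to the ratio. Now apply Theorem~\ref{main} to $A'$.
\end{proof}

\appendix
\section{Combinatorial tools}

\subsection{A random walk on a cycle}
We solve the linear relations met in the proof of Theorem~\ref{polynomial}. The walk is that of~\cite{NT}, placed on a cycle. The use of rotational symmetry follows Pollak's count of parking functions.

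\begin{prop}\label{parking}
Let $q>1$ and $r\geq2$. Let $H\colon\mathbb{Z}^r\to\mathbb{R}$ be a symmetric function satisfying
\begin{displaymath}
H(k_1+r,k_2,\ldots,k_r)=H(k_1,\ldots,k_r)-1,\qquad(q+1)H(k,k,*)=qH(k+1,k,*)+H(k-1,k,*).
\end{displaymath}
Then the average of $H$ over $\{1,\ldots,r\}^r$ is
\begin{displaymath}
H(1,\ldots,r)-\kappa_r(q)-\frac1{q^r-1}+\frac1{q-1}.
\end{displaymath}
\end{prop}
\begin{proof}
Place $r$ particles independently and uniformly on $\{1,\ldots,r\}$, and release them one at a time. While the current particle is congruent modulo $r$ to an earlier one, it moves right with probability $q/(q+1)$ and left otherwise. Then it stops.

By the hypotheses, the value of $H$ at the current positions is a bounded martingale. The final positions form a complete residue system modulo $r$, and the initial positions have expected sum $1+\cdots+r$. So the required average is $H(1,\ldots,r)-E/r$, where $E$ is the expected total displacement.

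After $k$ particles have stopped, the empty sites cut $\mathbb{Z}/r\mathbb{Z}$ into arcs. A particle starting at position $s$ of an arc of length $m$ leaves it on the right with probability $(1-q^{-s})/(1-q^{-m})$. Summed over the starting positions in this arc, its expected displacement is
\begin{displaymath}
e_m=\sum_{s=1}^{m-1}\Big(m\,\frac{1-q^{-s}}{1-q^{-m}}-s\Big)=\frac{m^2}2\cdot\frac{q^m+1}{q^m-1}-\frac m2\cdot\frac{q+1}{q-1}.
\end{displaymath}
Let $N_{k,m}$ be the expected number of arcs of length $m$, and put $N_m=\sum_{k=0}^{r-1}N_{k,m}$. Then $E=\frac1r\sum_mN_me_m$. Since the arc lengths add up to $r$, we also have $\sum_mmN_m=r^2$.

Clearly $N_r=1$. Let $m<r$, and put $n=r-m$ and $j=k-m+1$. If the sites $0$ and $m$ are empty, no particle has visited them. The particles on the two sides therefore behave as on independent cycles of lengths $m$ and $n$. On a cycle of length $n$ with $j<n$ particles, a given site is empty with probability $(n-j)/n$, by rotational symmetry. Hence, for $0\leq j<n$,
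\begin{displaymath}
N_{k,m}=r\Big(\frac mr\Big)^{m-1}t_j\cdot\frac1m\cdot\frac{n-j}n,\qquad t_j\coloneqq\binom{j+m-1}{j}\Big(\frac nr\Big)^j.
\end{displaymath}
Since $(j+1)t_{j+1}-jt_j=\frac mr(n-j)t_j$, the sum over $j$ telescopes, and we get
\begin{displaymath}
N_m=\frac{r^2}{m^2}\binom rm\frac{m^m(r-m)^{r-m}}{r^r}.
\end{displaymath}
Substituting, we find
\begin{displaymath}
\frac Er=\kappa_r(q)+\frac12\cdot\frac{q^r+1}{q^r-1}-\frac12\cdot\frac{q+1}{q-1}=\kappa_r(q)+\frac1{q^r-1}-\frac1{q-1}.\qedhere
\end{displaymath}
\end{proof}

\begin{thebibliography}{BKK07}

\bibitem[Ber95]{Ber} V.~Berkovich, \emph{The automorphism group of the Drinfeld half-plane}, C. R. Acad. Sci. Paris S\'er. I \textbf{321} (1995).

\bibitem[BE21]{BE} S.~Boucksom and D.~Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. \textbf{378} (2021).

\bibitem[BK24]{BK} J.~I. Burgos Gil and J.~Kramer, \emph{On the height of the universal abelian variety}, arXiv:2403.11745.

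\bibitem[BKK07]{BKK} J.~I. Burgos Gil, J.~Kramer and U.~K\"uhn, \emph{Cohomological arithmetic Chow rings}, J. Inst. Math. Jussieu \textbf{6} (2007).

\bibitem[BPS14]{BPS} J.~I. Burgos Gil, P.~Philippon and M.~Sombra, \emph{Arithmetic geometry of toric varieties. Metrics, measures and heights}, Ast\'erisque \textbf{360} (2014).

\bibitem[CD12]{CLD} A.~Chambert-Loir and A.~Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277.

\bibitem[CT09]{CLT} A.~Chambert-Loir and A.~Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier \textbf{59} (2009).

\bibitem[DH87]{DH} P.~Deligne and D.~Husem\"oller, \emph{Survey of Drinfeld modules}, Contemp. Math. \textbf{67} (1987).

\bibitem[Dri74]{Dr} V.~G. Drinfeld, \emph{Elliptic modules}, Math. USSR Sb. \textbf{23} (1974).

\bibitem[FYZ26]{FYZ} T.~Feng, Z.~Yun and W.~Zhang, \emph{Arithmetic volumes of moduli stacks of shtukas}, arXiv:2601.18557.

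\bibitem[Gek92]{Gek92} E.-U. Gekeler, \emph{On the arithmetic of some division algebras}, Comment. Math. Helv. \textbf{67} (1992).

\bibitem[Gek17]{Gek} E.-U. Gekeler, \emph{On Drinfeld modular forms of higher rank}, J. Th\'eor. Nombres Bordeaux \textbf{29} (2017); part II, J. Number Theory \textbf{232} (2022).

\bibitem[Hub13]{Hub} P.~Hubschmid, \emph{The Andr\'e--Oort conjecture for Drinfeld modular varieties}, Compos. Math. \textbf{149} (2013).

\bibitem[JvP22]{JvP} B.~Jung and A.-M. von Pippich, \emph{The arithmetic volume of the moduli space of abelian surfaces}, preprint (2022).

\bibitem[K\"uh01]{K} U.~K\"uhn, \emph{Generalized arithmetic intersection numbers}, J. Reine Angew. Math. \textbf{534} (2001).

\bibitem[Mah41]{Mah} K.~Mahler, \emph{An analogue to Minkowski's geometry of numbers in a field of series}, Ann. of Math. \textbf{42} (1941).

\bibitem[NT21]{NT} P.~Nadeau and V.~Tewari, \emph{A $q$-deformation of an algebra of Klyachko and Macdonald's reduced word formula}, arXiv:2106.03828.

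\bibitem[Per26a]{P1} G.~Y. Peralta Alvarez, \emph{Heights on toric varieties for singular metrics: Local theory}, arXiv:2601.14167.

\bibitem[Per26b]{P2} G.~Y. Peralta Alvarez, \emph{Heights on toric varieties for singular metrics: Global theory}, arXiv:2603.08243.

\bibitem[Pin13]{Pink} R.~Pink, \emph{Compactification of Drinfeld modular varieties and Drinfeld modular forms of arbitrary rank}, Manuscripta Math. \textbf{140} (2013).

\bibitem[Tag93]{Tag} Y.~Taguchi, \emph{Semi-simplicity of the Galois representations attached to Drinfeld modules over fields of ``infinite characteristics''}, J. Number Theory \textbf{44} (1993).

\bibitem[Wei20]{Wei} F.-T. Wei, \emph{On Kronecker terms over global function fields}, Invent. Math. \textbf{220} (2020).

\bibitem[Weil82]{Weil} A.~Weil, \emph{Adeles and algebraic groups}, Progr. Math. \textbf{23}, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
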